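# Higher Castelnuovo theory in linear degree, and Freiman's 3k−4 theorem modulo a prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eisenbud and Harris conjectured in 1982 that a curve of high genus in $\mathbb P^r$ lies on a surface of low degree, and proved this when the degree is exponential in $r$. We prove it for surfaces of degree at most $2r-4$ and curves of degree at least $48(r-1)$. We also prove the companion conjecture for finite sets with a threshold within a factor 4 of the conjectured one. Two consequences are a regularity bound for points not lying on low-degree curves, and Freiman's $3k-4$ theorem in $\mathbb Z/p$ for all sets of density at most $1/16$.

## 1. Introduction

All fields have characteristic 0.

Lee and Park [LP] show that a finite scheme of nearly maximal regularity owes its regularity to a rational normal curve. This is the first case of a classical expectation: points with a small Hilbert function should lie on a curve of small degree. Eisenbud and Harris [EH] made this precise. We follow the formulation in [P].

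Let $n\ge2$, $0\le\alpha\le n-1$ and $s=n+\alpha$. Write $d-1=\lambda s+\varepsilon$ with $0\le\varepsilon<s$, and put

$$\mu=\max\Big(0,\Big\lfloor\frac{\alpha-n+1+\varepsilon}{2}\Big\rfloor\Big),\qquad
h_\alpha(j)=\begin{cases}js-\alpha+1&1\le j\le\lambda,\\ d-\mu&j=\lambda+1,\\ d&j\ge\lambda+2,\end{cases}$$

$$\pi_\alpha=\sum_{j\ge1}(d-h_\alpha(j))=\binom\lambda2s+\lambda(\varepsilon+\alpha)+\mu .$$

A set of $d$ points is in *symmetric position* if it consists of the conjugates of a nondegenerate closed point with Galois group $S_d$. The generic hyperplane section of an integral curve is the main example.

**Conjecture 1.** Let $\Gamma\subset\mathbb P^n$ consist of $d\ge2n+2m+1$ points in symmetric position, with $h_\Gamma(2)=2n+m$ and $1\le m\le n-2$. Then $\Gamma$ lies on a curve of degree at most $n+m-1$.

**Conjecture 2.** An integral nondegenerate curve in $\mathbb P^{n+1}$ of degree $d\ge2n+2\alpha+1$ and arithmetic genus greater than $\pi_\alpha$ lies on a surface of degree less than $n+\alpha$.

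### Previous results

Conjecture 1 is due to Castelnuovo for $m=1$, and to Fano and Eisenbud–Harris for $m=2$. Petrakiev [P] proved it for $m=3$, $n\ge5$ and for $m=4$, $n\ge7$. Conjecture 2 is known for $\alpha\le1$ [EH] and for $\alpha=2$, $n\ge7$ [P]. For general $\alpha$, Eisenbud and Harris proved it for exponentially large degree, namely $d\ge2^{n+2}$ when $n\ge7$.

The Eisenbud–Green–Harris conjecture [EGH] grew out of these questions, and a proof was recently announced [O]. It yields a bound $d\le2^{O(\sqrt n)}$ in the setting of Conjecture 1 when the quadrics through $\Gamma$ cut out a finite scheme. We do not use it.

### New results

Call a closed point $\Gamma\in\mathbb P^n_K$ of degree $d$ **admissible** if it lies in no hyperplane, and either $d$ is prime or its Galois group contains $A_d$. This includes symmetric position. We identify $\Gamma$ with its $d$ geometric points.

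**Theorem A.** Let $\Gamma\subset\mathbb P^n$ be admissible of degree $d$, with $h_\Gamma(2)=2n+m$ and $1\le m\le n-1$. Suppose that
$$d\ge6n+10m .$$
Then $\Gamma$ lies on an integral curve over $\bar K$ of degree at most $n+m-1$ and arithmetic genus at most $m-1$. This curve is an irreducible component of the intersection of the quadrics through $\Gamma$.

**Theorem B.** Let $\Gamma\subset\mathbb P^n$ be admissible of degree $d\ge48n$, and let $0\le\alpha\le n-1$. Suppose that $\Gamma$ lies on no integral curve over $\bar K$ of degree less than $s=n+\alpha$. Then $h_\Gamma(j)\ge h_\alpha(j)$ for all $j\ne3$, and $\sum_{j\ge1}(d-h_\Gamma(j))\le\pi_\alpha$. In particular
$$\operatorname{reg}\Gamma\le\begin{cases}\lceil d/s\rceil+1&\text{if }\mu=0,\\ \lceil d/s\rceil+2&\text{if }\mu>0.\end{cases}$$

For $\alpha=1$ this is the bound $\tau(n,d)$ quoted in [LP, Theorem 1.3] from Trung–Valla and Nagel.

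**Theorem C.** Conjecture 2 holds for every $0\le\alpha\le n-1$ whenever $d\ge48n$.

**Theorem D.** Let $p$ be prime and let $A\subset\mathbb Z/p$ satisfy $|A+A|\le3|A|-4$ and $A+A\ne\mathbb Z/p$. Suppose that
$$p\ge10|A+A|-14|A|+14,$$
which is automatic if $|A|\le p/16$. Then $A$ lies in an arithmetic progression with at most $|A+A|-|A|+1$ terms.

The conclusion of Theorem D was previously known in the following ranges, in some cases with a mild lower bound on $|A|$ (see [G], [LS]).

| Authors | Doubling constant | Density |
|---|---|---|
| Rødseth, after Freiman | $2.4$ | $1/10.7$ |
| Lev–Shkredov | $2.59$ | $0.0045$ |
| Lev–Serra | $2.7652$ | $1.25\cdot10^{-6}$ |
| Green–Ruzsa | $3$ | $10^{-215}$ |
| **Theorem D** | $3$ | $1/16$ |

For doubling close to 2, higher densities than ours are known [G].

**What remains open.** We do not reach the conjectured thresholds. Admissibility is stronger than uniform position, and we do not treat nonreduced schemes. Eisenbud and Harris also define $\pi_\alpha$ for the endpoint $\alpha=n$, which we do not consider.

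### Method

We regard $\Gamma$ as a subspace $V$ of its residue field, as in [HLX] and [BSZ]. Suppose that three general elements of $V$ generate $V^2$ and that the quadrics through $\Gamma$ contain no common surface. Then Gorenstein duality bounds the degree of an isolated point of their intersection, and this forces a curve through $\Gamma$. If either assumption fails, we pass to a smaller subspace with no larger $m$, find a curve for it by induction, and lift that curve.

Several ingredients adapt classical ideas. These are Terracini's lemma, the infinitesimal lifting arguments of Laudal, Strano and Chiantini–Ciliberto, and flat extensions of moment matrices in the sense of Curto–Fialkow. For the analogous problem in function fields, where the curve is given in advance, see [CZ].

## 2. Preliminaries

Let $E/K$ be a field extension of degree $d\ge5$. Call it admissible if $d$ is prime or the Galois group of its normal closure contains $A_d$. An admissible extension has no proper intermediate field.

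For subspaces $U,U'\subset E$, let $UU'$ be the span of the products. A subspace $V\subset E$ of dimension $n+1\ge2$ defines an admissible point $\Gamma\in\operatorname{Proj}\operatorname{Sym}V=\mathbb P^n_K$ with residue field $E$, and $h_\Gamma(j)=\dim V^j$. Every admissible point of degree at least 5 arises in this way.

**Lemma 1.** Let $E/K$ be admissible and let $K'/K$ be finitely generated. If the algebraic closure of $K$ in $K'$ has degree less than $d$, then $E\otimes_KK'$ is an admissible field extension of $K'$.

*Proof.* The Galois group is replaced by a subgroup of index less than $d$. If $d$ is prime, this subgroup has order divisible by $d$, so it is transitive. Otherwise it contains $A_d$, because $A_d$ has no proper subgroup of index less than $d$. ∎

We use two published results.

**(K)** (Hou–Leung–Xiang [HLX].) If $E/K$ has degree $d$ and no proper intermediate field, then nonzero subspaces satisfy $\dim UU'\ge\min(d,\dim U+\dim U'-1)$.

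**(H)** (Harris; see [ACGH, Chapter III].) The generic hyperplane section of a geometrically integral nondegenerate curve of degree $e$ spans the hyperplane and has Galois group $S_e$.

Together they give Castelnuovo's inequality for such a curve $D\subset\mathbb P^n$:
$$h_D(j)-h_D(j-1)\ge\min(e,\ j(n-1)+1).\tag{1}$$
Suppose $e\le3n-2$, and put $c=e-n+\max(0,e-2n+1)$. Summing (1) gives
$$h_D(j)\ge je+1-c\quad(j\ge1),\qquad p_a(D)\le c .\tag{2}$$
Taking hyperplane sections also shows that an irreducible nondegenerate variety of dimension at least 2 in $\mathbb P^n_{\bar K}$ imposes at least $3n$ conditions on quadrics.

**Lemma 2.** Let $E/K$ be admissible, $\dim V=n+1$ and $d>2n+2$. For general $x,y\in V$ we have $\dim(xV+yV)=2n+1$.

*Proof.* Choose nonzero $x,y$ so that $P=xV+yV$ has maximal dimension. Suppose $xb=ya$ with $a,b\in V$. For $u\in V$ and $t\in K^*$, the space $(x+tu)V+yV$ contains $ub$. If $ub\notin P$, this space would be larger than $P$ for general $t$. Hence $bV\subset P$, and likewise $aV\subset P$.

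The element $f=a/x=b/y$ therefore satisfies $fP\subset P$. Since $0<\dim P<d$, we have $K(f)\ne E$, so $f\in K$. Thus the kernel of $(a,b)\mapsto xb-ya$ is one-dimensional. ∎

**Lemma 3.** Let $C$ be a smooth curve over a field $F$, and let $\varphi$ be a column of $k+2$ sections of a line bundle $L$. Let $\partial_1,\dots,\partial_k$ be derivations of $F$. For a local coordinate $t$ and any extensions of the $\partial_i$ to $F(C)$, the expression
$$\det(\varphi,\ d\varphi/dt,\ \partial_1\varphi,\dots,\partial_k\varphi)\,dt$$
is independent of all choices and defines a regular section of $\omega_C\otimes L^{k+2}$. Its value at a closed point $q$ can be computed by replacing $\partial_i\varphi$ with $\partial_i(\varphi(q))$, using the unique extension of $\partial_i$ to the residue field.

*Proof.* Two extensions of $\partial_i$ differ by a multiple of $d/dt$. Changing the trivialization of $L$ rescales all columns and adds multiples of $\varphi$ to them. So the expression is well defined.

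Take $t$ to be a uniformizer at $q$. Then $\mathcal O_{C,q}$ is essentially étale over $F[t]$, so the extension with $\partial_it=0$ preserves $\mathcal O_{C,q}$ and its maximal ideal. This gives regularity and the last assertion. ∎

## 3. The intersection of the quadrics

In Sections 3 and 4, $V\subset E$ satisfies the hypotheses of Theorem A. Put
$$S=\operatorname{Sym}V\big/\big(\ker(\operatorname{Sym}^2V\to V^2)\big),\qquad X=\operatorname{Proj}S .$$
Thus $S_1=V$, $S_2=V^2$, and $X$ is the intersection of the quadrics through $\Gamma$.

Call $V$ **good** if there is a finitely generated extension $K'/K$ such that $E'=E\otimes_KK'$ is a field and $X_{K'}$ contains a geometrically integral curve $D$ through $\Gamma$.

**Lemma 4.**

(a) Any such $D$ has degree at most $n+m-1$ and arithmetic genus at most $m-1$. It is smooth at $\Gamma$ and is a geometric irreducible component of $X$. In particular, Theorem A holds for good $V$.

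(b) Let $K'/K$ be finitely generated with $E'$ a field. Let $C/K'$ be a smooth, projective, geometrically connected curve with a closed point $q$ whose residue field is $E'$. Let $L$ be a line bundle of degree less than $d/2$, trivialized at $q$. If the image of $H^0(L)\to E'$ contains $uV$ for some $u\in E'^*$, then $V$ is good.

*Proof.* (a) The curve $D$ is nondegenerate, and $h_D(2)\le2n+m\le3n-1$. The bounds follow from (1) and (2).

The curve has at most $m-1<d$ singular geometric points, so it is smooth at the closed point $\Gamma$. A component of $X_{\overline{K'}}$ strictly containing $D$ would impose at least $3n$ conditions on quadrics, which is impossible. So $D$ is a component, and hence is defined over $\bar K$.

(b) Rescale the trivialization so that $u=1$. Evaluation at $q$ is injective on $H^0(L)$ and on $H^0(L^2)$, since $2\deg L<d$. So $V$ lifts to a linear system defining a map $C\to\mathbb P^n$ that sends $q$ to $\Gamma$. Every quadric through $\Gamma$ vanishes on the image. ∎

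For the rest of this section, assume that
$$V^2=xV+yV+zV\quad\text{for general }x,y,z\in V.\tag{3}$$
Put $B=S/(x)$ and $G=S/(x,y)$. By (3), $zG_j=G_{j+1}$ for $j\ge1$. Lemma 2 then gives
$$\dim G_j\le\dim G_2=m-1\qquad(j\ge2).\tag{4}$$
Hence $\dim X\le2$, and the two-dimensional components of $X$ have total degree at most $m-1$.

We will use Gorenstein quotients. Let $R$ be a standard graded algebra and $\xi$ a nonzero functional on $R_j$. Put $\bar R_i=R_i/\{r:\xi(rR_{j-i})=0\}$ for $0\le i\le j$. Then $\bar R$ is a quotient algebra of $R$, and the pairings $\bar R_i\times\bar R_{j-i}\to K$ are perfect. Multiplication by a linear form $\bar R_i\to\bar R_{i+1}$ is the transpose of multiplication $\bar R_{j-i-1}\to\bar R_{j-i}$.

**Proposition 5.** If (3) holds and $\dim X\le1$, then $V$ is good.

*Proof.* **Step 1: $G_4=0$.** Otherwise take a Gorenstein quotient $\bar G$ with $j=4$. The maps $z:\bar G_1\to\bar G_2$ and $z:\bar G_2\to\bar G_3$ are surjective and are transposes of each other. So both are isomorphisms.

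For $a\in V$ put $\theta_a=z^{-1}a\in\operatorname{End}(\bar G_1)$. Then $z^2\theta_a\theta_b=ab$ as maps $\bar G_1\to\bar G_3$. Hence the $\theta_a$ commute and satisfy all the quadratic equations of $X$. Moreover $\theta_x=\theta_y=0$ and $\theta_z=1$.

Since $\bar G_1\neq0$, there is a common eigenvector over $\bar K$. Its eigenvalues define a point of $X\cap\{x=y=0\}$. This is impossible, because $\dim X\le1$ and $x,y$ are general.

It follows that $yB_j=B_{j+1}$ for $j\ge3$. Since $\dim B_2=n+m-1$, (4) gives
$$\dim B_j\le\dim B_2+\dim G_3\le n+2m-2\qquad(j\ge3).\tag{5}$$

**Step 2: as a $K[y,z]$-module, $B$ is presented in degrees at most 4.** Write $B=K[y,z,u_1,\dots,u_{n-2}]/I$, with $I$ generated by quadrics. By (3), $B/(y,z)=K[u]/(u)^2$, so $B$ is generated in degrees at most 1. Its minimal relations are measured by
$$T=\operatorname{Tor}_1^{K[y,z]}(B,K)=\ker\big(I/(y,z)I\twoheadrightarrow(u)^2\big).$$

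The $K[u]$-module $I/(y,z)I$ is generated in degree 2, and the relations of $(u)^2$ are generated in degree 3. So $T$ is generated over $K[u]$ in degrees at most 3. On the other hand, $T$ is the Koszul homology $H_1(y,z;B)$. It is therefore a $B/(y,z)$-module and is killed by $(u)^2$. Hence $T_j=0$ for $j\ge5$.

**Step 3: for $j\ge7$, no nonzero element of $B_j$ is killed by a power of $y$.** Let $\xi$ be any nonzero functional on $B_j$, with Gorenstein quotient $\bar B$. The map $y:\bar B_3\to\bar B_4$ is surjective. So is its transpose $y:\bar B_{j-4}\to\bar B_{j-3}$, since $j-4\ge3$. It is thus an isomorphism, and we put $\theta=y^{-1}z\in\operatorname{End}(\bar B_3)$.

Define a graded $K[y,z]$-module
$$M=\bar B_0\oplus\bar B_1\oplus\bar B_2\oplus\big(K[y]\otimes\bar B_3\big).$$
On the first three summands $y$ and $z$ act as in $\bar B$. On the last, $z$ acts as $y\otimes\theta$. The actions commute because $\theta(yb)=zb$ for $b\in\bar B_2$.

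The natural map $M\to\bar B$ is $K[y,z]$-linear and is an isomorphism in degrees at most 4. By Step 2, the quotient map $B\to\bar B$ factors through $M$. Since $y$ is injective on $M_{\ge3}$, an element of $B_j$ killed by a power of $y$ maps to zero in $M$, and so is killed by $\xi$. As $\xi$ was arbitrary, that element is zero.

**Step 4: $\Gamma$ is not isolated in $X$.** Suppose it is. Let $\mathfrak p\subset S$ be its homogeneous prime, and let $J$ be the ideal of elements killed by a power of $\mathfrak p$. Since $\mathfrak p$ is a minimal prime, $\dim J_j\ge d$ for large $j$.

No associated prime of $S/J$ contains $\mathfrak p$. In particular the irrelevant ideal is not associated, so the general form $x$ is a nonzerodivisor on $S/J$. Hence $J/xJ$ embeds in $B$. It has finite length because $x\notin\mathfrak p$, so Step 3 gives $J_j=xJ_{j-1}$ for $j\ge7$. Using (5),
$$d\le\dim J_6\le\sum_{j=0}^6\dim B_j\le(2n+m)+4(n+2m-2)=6n+9m-8,$$
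a contradiction.

**Conclusion.** By (5), the curves in $X_{\bar K}$ have total degree at most $n+2m-2<d$. One of them meets $\Gamma$, by Step 4. It has fewer than $d$ conjugates, so it is defined over an extension $K'$ of degree less than $d$. By Lemma 1, $\Gamma$ remains a single closed point over $K'$, so the curve contains all of $\Gamma$. ∎

## 4. Proof of Theorem A

We prove by induction on $n$ that $V$ is good.

The induction will be applied as follows. Let $F/K$ be an extension as in Lemma 1. Let $V_1\subset V_F=V\otimes_KF$ be a nonzero subspace of codimension $\rho\ge1$ with
$$\dim V_1^2\le\dim V^2-3\rho .\tag{6}$$
Its invariants satisfy $n_1=n-\rho$ and $m_1\le m-\rho\le n_1-1$. Also $m_1\ge1$ by (K). So $V_1$ satisfies the hypotheses of Theorem A and is good by induction. When $n=2$ these inequalities show that no such $V_1$ exists, so no separate base case is needed.

Normalize the curve given by Lemma 4(a). We obtain a finitely generated extension $F'/F$ and a smooth, projective, geometrically connected curve $C/F'$. It has a closed point $q$ with residue field $E'=E\otimes_KF'$, and a line bundle $L$ trivialized at $q$, such that
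$$V_1\subset\operatorname{im}\big(H^0(L)\to E'\big),\qquad e=\deg L\le n+m-1,\qquad g(C)\le m-1 .\tag{7}$$

By Proposition 5, only two cases remain.

### Case 1: condition (3) fails

Let $F$ be the function field of the affine space $V\times V\times V$, and let $x,y,z\in V_F$ be the generic triple. The $K$-derivations $\partial$ of $F$ act on $E\otimes_KF$ through the second factor. The triple $(\partial x,\partial y,\partial z)$ can be prescribed arbitrarily in $V_F\times V_F\times V_F$.

Choose a nonzero functional $\beta$ on $V_F^2$ that kills $xV_F+yV_F+zV_F$. Let $\rho\ge1$ be the rank of the bilinear form $(a,b)\mapsto\beta(ab)$, and let $V_1$ be its kernel. Then $x,y,z\in V_1$.

Differentiating $\beta(ua)=0$ gives
$$(\partial\beta)(ua)=-\beta(\partial u\cdot a)\qquad(u\in V_1,\ a\in V_F).\tag{8}$$
Taking $a\in V_1$ shows that every $\partial\beta$ kills $V_1^2$.

Consider the linear map
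$$\psi\longmapsto\big(\psi(x\,\cdot),\ \psi(y\,\cdot),\ \psi(z\,\cdot)\big)$$
on the annihilator of $V_1^2$ in $(V_F^2)^*$. By (8), the images of the $\partial\beta$ fill a space of dimension $3\rho$. The kernel contains $\beta$. So the annihilator has dimension at least $3\rho+1$. This proves (6), and we obtain (7).

Regard $x,y,z$ as sections of $L$. The Wronskian $x\,dy-y\,dx$ is a nonzero section of $\omega_C\otimes L^2$. This bundle has degree less than $d$, so the value $r\in E'$ of the Wronskian at $q$ is nonzero.

Given $a\in V$, choose $\partial$ with $(\partial x,\partial y,\partial z)=(0,0,a)$, and extend it to $F'$. Lemma 3, with $\varphi=(x,y,z)$, gives a section of $\omega_C\otimes L^3$ whose value at $q$ is $ra$. Thus $rV$ lies in the image of $H^0(\omega_C\otimes L^3)$. Since
$$\deg(\omega_C\otimes L^3)=3e+2g(C)-2\le3n+5m-7<d/2,$$
Lemma 4(b) shows that $V$ is good.

### Case 2: condition (3) holds and $\dim X=2$

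Let $F$ be the function field of a two-dimensional component of $X$. By (4), this component has at most $m-1<d$ geometric components, so Lemma 1 applies to $F$.

The generic point of the component gives a point $o\in X(F)$. Let $V_1\subset V_F$ be the hyperplane of forms vanishing at $o$. Then
$$\dim V_F^2/V_1^2=1+\dim T_oX_F\ge3 .$$
So (6) holds with $\rho=1$, and we obtain (7).

Write $V_F=V_1\oplus Fa$. We claim that $aV_1\cap V_1^2\ne0$. Otherwise (K) gives $\dim V_1V_F\ge(2n-1)+n$. Evaluation at $o$ is a nonzero functional on $V_F^2$ that kills $V_1V_F$. We would get $\dim V^2\ge3n$, a contradiction.

So there is a nonzero $u\in V_1$ with $uV_F\subset V_1^2$. Hence $uV$ lies in the image of $H^0(L^2)$. Since $2e<d/2$, Lemma 4(b) shows that $V$ is good.

This completes the induction and proves Theorem A. ∎

## 5. Proof of Theorem B

Write $h=h_\Gamma$. We first treat points that are already known to lie on a curve. The curve need not be projectively normal, so Clifford's theorem does not apply directly.

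**Lemma 6.** Let $\Gamma\subset\mathbb P^n_K$ be a nondegenerate closed point of degree $d\ge48n$. Suppose it lies in the smooth locus of a geometrically integral curve $D$ of degree $e\le3n-2$. If $j\ge2$ and $w=d-h(j)>0$, then
$$h(j)-h(j-1)\ge\min(e,\ 2n-1,\ n+w-1).$$

*Proof.* If $je<d$, then $h=h_D$ in degrees at most $j$, and (1) applies. So assume $je\ge d$, which gives $j>16$.

Let $C$ be the normalization of $D$, and let $L=\mathcal O_C(1)$. The number $c$ in (2) satisfies
$$g(C)\le c\le e-1,\qquad c<h_D(2)=\dim V^2 .$$

Let $W_i\subset E$ be the orthogonal complement of $V^i$ for the trace form. Then $\dim W_i=d-h(i)$ and $VW_i\subset W_{i-1}$. It suffices to prove
$$\dim VW_j\ge w+\min(e,2n-1,n+w-1).\tag{9}$$

*Lifting $W_j$ to the curve.* Put $\Omega_i=H^0(\omega_C(\Gamma)\otimes L^{-i})$. For $i\ge2$, the residue map $\Omega_i\to E$ is injective, because $2g(C)-2<2e$. By Serre duality, its image is the orthogonal complement of the image of $H^0(L^i)$. So we may regard $\Omega_i$ as a subspace of $W_i$. Its codimension is at most $h^0(L^i)-h_D(i)\le c$.

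Let $\eta\in W_j$. Since $\dim V^2>c$, there is a nonzero $f\in V^2$ with $f\eta\in\Omega_{j-2}$. Dividing this section by $f\in H^0(L^2)$ gives a rational section $\tilde\eta$ of $\omega_C(\Gamma)\otimes L^{-j}$ with residue $\eta$.

The section $\tilde\eta$ is independent of $f$ and linear in $\eta$. Indeed, after clearing at most three denominators, each required identity compares two elements of some $\Omega_i$, with $i\ge j-6$, that have the same residue.

Let $\tilde W$ be the space of these lifts. A general element of $\tilde W$ has at each point the largest pole order that occurs in $\tilde W$. Its denominator $f$ therefore satisfies $f\tilde W\subset\Omega_{j-2}$. Hence $fV\tilde W\subset\Omega_{j-3}$, and injectivity of the residue map gives $\dim VW_j=\dim V\tilde W$.

*Counting on the curve.* Extend scalars so that $x\in V$ is generic, and evaluate on the divisor $Z$ of $x$. The image of $V$ has dimension $n$. The image of $\tilde W$ has dimension at least $\min(w,n)$, because $Z$ contains $n$ independent generic points of $C$. By (H) and (K), the image of $V\tilde W$ has dimension at least $\min(e,\ n+\min(w,n)-1)$. The kernel contains $x\tilde W$, which has dimension $w$. This proves (9). ∎

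We now prove Theorem B. The definitions give
$$h_\alpha(j)\le\min(d,\ js-\alpha+1)\le\min(d,\ j(2n-1)-n+2).\tag{10}$$

**Case (i): $h(2)\ge3n$ and $h(4)\ge9n-3$.** By (K), $h(3)\ge4n$ and
$$h(4k+i)\ge\min\big(d,\ k(9n-4)+h(i)\big)\qquad(0\le i\le3).$$
Comparison with (10) gives $h(j)\ge h_\alpha(j)$ for $j\ne3$. Moreover
$$h(3)+h(4)\ge13n-3\ge h_\alpha(3)+h_\alpha(4).$$
Both asserted inequalities follow.

**Case (ii): all other cases.** We first show that, after a finitely generated extension over which $\Gamma$ remains a closed point, there is a curve $D$ as in Lemma 6.

If $h(2)\le3n-1$, this follows from Section 4 and Lemma 4(a).

Otherwise $h(2)\ge3n$ and $h(4)\le9n-4$. Apply Section 4 to the subspace $V^2$, whose invariants are $N=h(2)-1$ and $M=h(4)-2N$. We have $1\le M\le N-1$ and
$$6N+10M=10h(4)-14N<48n .$$
The resulting curve lies on every quadric through the Veronese image of $\Gamma$, so it lies on the Veronese variety. It is therefore the image of a curve $D\subset\mathbb P^n$, smooth at $\Gamma$, whose degree satisfies $2e\le h(4)-h(2)\le6n-4$.

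By hypothesis $e\ge s$. So whenever $j\ge2$ and $w=d-h(j)>0$, Lemma 6 gives
$$h(j)-h(j-1)\ge\min(s,\ n+w-1).\tag{11}$$

We have $h(1)=h_\alpha(1)$. Suppose that $j\le\lambda$ is minimal with $h(j)<h_\alpha(j)$. Then $w\ge\alpha+1$, so (11) gives $h(j)\ge h_\alpha(j-1)+s=h_\alpha(j)$, a contradiction.

Now take $j=\lambda+1$ and suppose $w>0$. By (11),
$$\varepsilon+\alpha\ge d-h(\lambda)\ge w+\min(s,\ n+w-1).$$
Since $\varepsilon<s$, this forces $w\le\alpha$, and then $2w\le\varepsilon+\alpha-n+1$. So $w\le\mu$. Finally $w<n$, so (K) gives $h(\lambda+2)=d$. Thus $h\ge h_\alpha$ in all degrees.

The regularity bound follows because $\operatorname{reg}\Gamma=1+\min\{j:h(j)=d\}$ and $\lambda+1=\lceil d/s\rceil$. ∎

## 6. Proof of Theorem C

Let $C_0\subset\mathbb P^{n+1}_k$ be the given curve, with $k$ algebraically closed. Let $\Gamma=C_0\cap H$ be its generic hyperplane section, which is admissible by (H). Castelnuovo's genus inequality [EH, Corollary 3.2] gives
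$$\pi_\alpha<p_a(C_0)\le\sum_{j\ge1}(d-h_\Gamma(j)).$$

So we are in Case (ii) of Section 5, and the curve $D\subset H$ constructed there has degree $e<s\le2n-1$. It is defined over a finitely generated field $F/k$, and $\Gamma$ is a smooth closed point of it. Its normalization $C$ has genus at most $n-2$, by (2). It remains to show that $D$ is the hyperplane section of a surface defined over $k$.

Let $\varphi$ be the column of coordinates of $\mathbb P^{n+1}$, viewed as sections of $L=\mathcal O_C(1)$. Let $\partial_1,\partial_2$ be $k$-derivations of $F$. By Lemma 3, the $4\times4$ minors of
$$(\varphi,\ d\varphi/dt,\ \partial_1\varphi,\ \partial_2\varphi)$$
are sections of $\omega_C\otimes L^4$, which has degree less than $10n<d$.

The point $\varphi(\Gamma)$ lies on the curve $C_0$, which is defined over $k$. So $\varphi(\Gamma)$, $\partial_1(\varphi(\Gamma))$ and $\partial_2(\varphi(\Gamma))$ are linearly dependent. All the minors therefore vanish at $\Gamma$, and hence vanish identically.

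The $k$-derivations of $F(C)$ are spanned by $d/dt$ and by extensions of derivations of $F$. Since $\varphi$ and $d\varphi/dt$ are independent, $\varphi$ and all its first derivatives span a space of dimension at most 3. The ratios of the coordinates thus generate a field of transcendence degree at most 2 over $k$.

Let $\Sigma$ be the closure of the image of $D\to\mathbb P^{n+1}_k$. It is irreducible of dimension at most 2, and it contains $C_0$. Its generic hyperplane section contains $D$, so $\Sigma$ is a surface. By Bertini's theorem that section is geometrically integral, and hence equals $D$. Therefore $\deg\Sigma=e<n+\alpha$. ∎

## 7. Proof of Theorem D

Take $E=\mathbb C(\tau)$ and $K=\mathbb C(\tau^p)$, and let $V$ be the $K$-span of the $\tau^a$ with $a\in A$. Then $\dim V=|A|$ and $\dim V^2=|A+A|$.

Put $n=|A|-1$ and $m=|A+A|-2n$. The Cauchy–Davenport theorem gives $m\ge1$. The hypotheses say that $m\le n-1$ and $p\ge6n+10m$. Theorem A therefore gives an irreducible component $D\supset\Gamma$ of $X_{\bar K}$, which is a curve of degree at most $|A+A|-|A|$.

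After rescaling the coordinates over $\bar K$,
$$\Gamma=\{(\zeta^a)_{a\in A}:\zeta^p=1\}.$$
The quadrics through $\Gamma$ are spanned by the binomials $x_ax_b-x_{a'}x_{b'}$ with $a+b=a'+b'$ in $\mathbb Z/p$. So $X$ meets the coordinate torus in a closed subgroup.

Since $D$ contains the identity, it is the closure of the identity component of this subgroup. That component is a one-dimensional torus
$$\{(t^{w_a})_{a\in A}:t\in\bar K^*\},$$
where the $w_a$ are integers with minimum $w_{a_0}=0$ and greatest common divisor 1. The degree of $D$ is $\max_aw_a$.

Let $\zeta$ be a primitive $p$-th root of unity. Since $\Gamma\subset D$, there is a $t$ with $\zeta^{a-a_0}=t^{w_a}$ for all $a\in A$. The gcd condition gives $t^p=1$, so $t=\zeta^b$ for some $b$. Hence
$$a\equiv a_0+bw_a\pmod p,\qquad0\le w_a\le|A+A|-|A|,$$
for every $a\in A$. ∎

## References

[ACGH] E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, *Geometry of Algebraic Curves I*, Springer, 1985.

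[BSZ] C. Bachoc, O. Serra, G. Zémor, *An analogue of Vosper's theorem for extension fields*, arXiv:1501.00602.

[CZ] A. Couvreur, G. Zémor, *Freiman's 3k−4 theorem for function fields*, arXiv:2408.00183.

[EGH] D. Eisenbud, M. Green, J. Harris, *Higher Castelnuovo theory*, Astérisque 218 (1993), 187–202.

[EH] J. Harris, with the collaboration of D. Eisenbud, *Curves in Projective Space*, Presses de l'Université de Montréal, 1982.

[G] D. Grynkiewicz, *The 3k−4 theorem modulo a prime: high density for A+B*, arXiv:2402.15028.

[HLX] X.-D. Hou, K. H. Leung, Q. Xiang, *A generalization of an addition theorem of Kneser*, J. Number Theory 97 (2002), 1–9.

[LP] D. Lee, E. Park, *Castelnuovo–Mumford regularity of finite schemes*, arXiv:2412.15096.

[LS] V. Lev, O. Serra, *Towards 3n−4 in groups of prime order*, arXiv:2302.08465.

[O] OpenAI, *Commuting division-coefficient forms and the Artinian Eisenbud–Green–Harris conjecture*, preprint, 2026.

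[P] I. Petrakiev, *A step in Castelnuovo theory via Gröbner bases*, arXiv:math/0604517.
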